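\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{ex}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\bl}{\bullet}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
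\newcommand{\ra}{\rangle}
\newcommand{\midp}{\operatorname{mid}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Exp}{\operatorname{Exp}}

\title{Pontrjagin classes and the existence of\\ compact Clifford--Klein forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if a homogeneous space of reductive type has a compact Clifford--Klein form, then the normal bundle of its maximal compact orbit is stably trivial as a topological bundle. In particular, its rational Pontrjagin classes vanish. A version in families sharpens Morita's cohomological obstruction. With two further arguments, we settle the existence problem for all indefinite Grassmannians over $\R$, $\C$ and $\Ha$ other than the real pseudo-hyperbolic spaces, and among the latter we exclude $\Hyp^{4,2}$ and $\Hyp^{8,6}$. This answers a question of Kassel--Morita--Tholozan and disproves one of their conjectures.
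\end{abstract}

\section{Introduction}

A Clifford--Klein form of a homogeneous space $G/H$ is a manifold $\Gamma\bs G/H$, where $\Gamma$ is a discrete subgroup of $G$ whose action on $G/H$ is proper and free. We are concerned with the following problem of Kobayashi.

\begin{prob}\label{prob} (\cite{Kob89})
Which homogeneous spaces of reductive type have a compact Clifford--Klein form?
\end{prob}

Kobayashi conjectured that a compact form exists only if a standard one does, that is, one for which $\Gamma$ is a lattice in a reductive subgroup acting properly and cocompactly on $G/H$ (see \cite{Kob01} \cite{KY}). Building on Kobayashi--Ono \cite{KO}, Morita \cite{Mor15} proved that a compact form can exist only if
\[
\pi^\ast: H^\bl(G_U/H_U;\C)\to H^\bl(G_U/K_H;\C)
\]
is injective. Tholozan \cite{Tho} and Morita \cite{Mor17} later refined this obstruction. The strongest topological obstruction so far is due to Kassel--Morita--Tholozan \cite[Theorem 1.3]{KMT}. It concerns the normal bundle $N$ of the compact orbit $X=K/K_H$ in $G/H$, and says that the sphere bundle of $N$ must be fibre-homotopically trivial. For a Grassmannian this gives only divisibility conditions, because every vector bundle over $X$ has a multiple with that property.

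\begin{ex}\label{ex:Hpq}
The pseudo-hyperbolic space $\Hyp^{p,q}=O(p,q+1)/(O(p,q)\times O(1))$, with $p,q>0$, has compact forms when $(p,q)=(2k,1)$, $(4k,3)$ or $(8,7)$. Kobayashi's space form conjecture asserts that there are no other cases. By \cite[Theorem 1.7]{KMT}, $p$ must be divisible by a certain power $2^{\nu(q)}$. The smallest signatures left open there are $(4,2)$, $(8,2)$, $(8,4)$, $(8,5)$ and $(8,6)$.
\end{ex}

We say that two real vector bundles are \emph{stably topologically isomorphic} if their classifying maps to $B\mathit{TOP}$ are homotopic. Our main result is the following.

\begin{thm}\label{thm:main}
{\rm (see Convention~\ref{conv:red} for notation)}
Let $\Gamma\bs G/H$ be a compact Clifford--Klein form with $\Gamma$ torsion-free. Put $B=\Gamma\bs G/K$ and $Y=\Gamma\bs G/K_H$, and let $\N$ be the vector bundle $(\Gamma\bs G)\times_{K_H}(\p\cap\q)$ over $Y$.
\begin{enumerate}[(1)]
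\item The two pull-backs of $\N$ to $Y\times_BY$ are stably topologically isomorphic.
\item $N$ is stably topologically trivial. In particular, its rational Pontrjagin classes and its Stiefel--Whitney classes vanish in positive degree.
\item If $G/H$ is a symmetric space of dimension at least $5$, there is a homeomorphism $G/H\simeq N\to X\times\R^d$, $d=\dim(\p\cap\q)$, which is properly homotopic to a fibre-preserving map.
\end{enumerate}
\end{thm}

The proof compares two translates of $H/K_H$ in $G/K$ by means of the midpoint map. This gives a homotopy equivalence of vector bundles with bounded control, and controlled topology turns it into a homeomorphism. The last step follows an idea of Ferry--Weinberger \cite{FW}.

Part (1) strengthens the theorem of \cite{Mor15} as follows. Suppose that $G$ and $H$ are connected. Let $\varpi:G_U/K_H\to G_U/K$ be the projection and $\varpi_!$ the integration along its fibres. Let $P_i$ be the $i$-th Pontrjagin class of $G_U\times_{K_H}(\p\cap\q)$. Let $J$ be the ideal of $H^\bl(G_U/K_H;\C)$ generated by the classes
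\[
P_i\cdot\varpi^\ast\varpi_!(u)-\varpi^\ast\varpi_!(P_i\cdot u)\qquad(i\geq1,\ u\in H^\bl(G_U/K_H;\C)).
\]

\begin{cor}\label{cor:coh}
If $G/H$ has a compact Clifford--Klein form, then $\pi^\ast$ remains injective as a map $H^\bl(G_U/H_U;\C)\to H^\bl(G_U/K_H;\C)/J$.
\end{cor}

For the applications, write $U(p,q;\F)$ for $O(p,q)$, $U(p,q)$ or $Sp(p,q)$ according as $\F=\R$, $\C$ or $\Ha$.

\begin{thm}\label{thm:grass}
Let $p,q,r\geq1$ and $(\F,r)\neq(\R,1)$. The indefinite Grassmannian
\[
U(p,q+r;\F)/(U(p,q;\F)\times U(r;\F))
\]
has a compact Clifford--Klein form exactly in the following cases:
\begin{enumerate}[(1)]
\item $\F=\C$, $q=r=1$ and $p$ is even;
\item $\F=\R$ and $(p,q,r)=(4,1,2)$ or $(4,1,3)$.
\end{enumerate}
Standard forms exist in these cases, so Kobayashi's conjecture holds for all these spaces.
\end{thm}

\begin{thm}\label{thm:sporadic}
The following symmetric spaces have no compact Clifford--Klein form:
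\begin{enumerate}[(1)]
\item $Sp(8,\R)/U(3,1)$, where $Sp(8,\R)\subset GL(8,\R)$;
\item $\Hyp^{q+2,q}$ for even $q\geq2$; in particular, $\Hyp^{4,2}$ and $\Hyp^{8,6}$.
\end{enumerate}
\end{thm}

Two of these results need more than topology. The case $\F=\R$, $q=1$ of Theorem~\ref{thm:grass} uses an incidence structure on isotropic lines (Section~\ref{s:lines}), and Theorem~\ref{thm:sporadic}~(2) uses a count of orbit points (Section~\ref{s:count}). Both arguments rely on theorems of Kassel--Tholozan \cite{KT}.

\begin{rem}
Here is how these results relate to earlier work.
\begin{itemize}
\item According to \cite{KMT}, Yoshino had suggested a link between Problem~\ref{prob} and the triviality of $N$. For the tangential analogue of the problem, introduced in \cite{KY}, Pontrjagin classes were used by Tojo \cite{Toj}.
\item Concerning Theorem~\ref{thm:grass}, the divisibility conditions of \cite[Theorem 1.6]{KMT} leave infinitely many $p$ undecided for each $(\F,q,r)$. Earlier partial results are in \cite{Kob92} \cite{Mor15} \cite{Tho} \cite{Mor17}.
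\item The space in Theorem~\ref{thm:sporadic}~(1) is the one left out of \cite[Theorem 1.4 (3)]{KMT}.
\item In Theorem~\ref{thm:sporadic}~(2), the new cases are $q=2$ and $q=6$. The case of $\Hyp^{4,2}$ is \cite[Question 1.15]{KMT}. Li \cite{Li} recently excluded it for subgroups $\Gamma$ of the split group $G_2$.
\item The tangential space of $\Hyp^{4,2}$ does have compact forms \cite[Theorem 1.1.6]{KY}. Hence Theorem~\ref{thm:sporadic}~(2) disproves \cite[Conjecture 1.14]{KMT}, which predicts that a space has compact forms exactly when its tangential space does.
\end{itemize}
The space form conjecture itself is not proved here; see Section~\ref{s:remarks}.
\end{rem}

\section[Preliminaries and proof of Theorem 1.3]{Preliminaries and proof of Theorem~\ref{thm:main}}

\begin{conv}\label{conv:red}
$H\subset G$ are closed subgroups of some $GL(k,\R)$, stable under transposition and with finitely many components. We put $K=G\cap O(k)$ and $K_H=H\cap O(k)$. We write $\g=\mathfrak k\oplus\p$ for the Cartan decomposition and $\q$ for the orthogonal complement of $\h$ in $\g$. Then $X=K/K_H$ and $N=K\times_{K_H}(\p\cap\q)$, and $N$ is diffeomorphic to $G/H$ by \cite[Lemma 2.7]{Kob89}. In Corollary~\ref{cor:coh}, $G_U$ and $H_U$ are the compact real forms of the complexifications of $G$ and $H$, which are assumed to be closed as in \cite{Mor15}.
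\end{conv}

If $\Gamma\bs G/H$ is compact, then $\Gamma$ is finitely generated. By Selberg's lemma we may therefore assume that $\Gamma$ is torsion-free and contained in the identity component of $G$ when proving non-existence.

We need two results from topology. Let $\beta$ be an open cover of a space $E'$. A proper map $f:E\to E'$ is a \emph{$\beta$-equivalence} if it has a proper homotopy inverse $f'$ with the following property. Each track of the homotopy $ff'\simeq\mathrm{id}$, and the image under $f$ of each track of the homotopy $f'f\simeq\mathrm{id}$, lies in a member of $\beta$.

\begin{fact}\label{fact:CF} {\rm (Chapman--Ferry \cite{CF})}
Let $E'$ be a manifold without boundary of dimension $n\geq5$, and let $\alpha$ be an open cover of $E'$. There is an open cover $\beta$ such that every $\beta$-equivalence from an $n$-manifold without boundary to $E'$ is $\alpha$-close to a homeomorphism.
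\end{fact}

\begin{fact}\label{fact:Nov} {\rm (Thom, Novikov \cite{Nov}; see \cite{KS})}
Stably topologically isomorphic vector bundles have the same Stiefel--Whitney classes and the same rational Pontrjagin classes.
\end{fact}

Let $E$ and $E'$ be Euclidean vector bundles of the same rank over a closed manifold $M$. We call a fibre-preserving continuous map $f:E\to E'$ a \emph{bounded equivalence} if there are a fibre-preserving map $f':E'\to E$ and fibre-preserving homotopies $h:\mathrm{id}\simeq f'f$ and $h':\mathrm{id}\simeq ff'$ such that the tracks of $h$, $h'$, $fh$ and $f'h'$ have uniformly bounded diameter.

\begin{lem}\label{lem:bounded}
If there is a bounded equivalence $f:E\to E'$, then $E$ and $E'$ are stably topologically isomorphic. If $\dim E\geq5$, then $f$ is properly homotopic to a homeomorphism.
\end{lem}

\begin{proof}
Let $R$ bound the diameters. Since $f'f$ and $ff'$ move points by at most $R$, all our maps and homotopies are proper.

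Suppose first that $\dim E\geq5$. Choose $\alpha$ so fine that $\alpha$-close proper maps are properly homotopic, and take $\beta$ from Fact~\ref{fact:CF}. Choose a decreasing sequence $\varepsilon_k>0$ such that any subset of a fibre of $E'$ which has diameter less than $\varepsilon_k$ and meets $\{|w|\leq k\}$ lies in a member of $\beta$. Choose $0=r_0<r_1<\cdots$ with increasing gaps, all larger than $R$, and with $Rk/r_k<\varepsilon_{k+2}$ for $k\geq 1$. Let $\lambda$ be the piecewise linear function with $\lambda(r_k)=k$, and put $\kappa(w)=\lambda(|w|)w/|w|$.

Then $\kappa$ is a homeomorphism of $E'$ isotopic to the identity. As $\lambda$ is concave, the local Lipschitz constant of $\kappa$ in a fibre is at most $1/r_1$ everywhere, and at most $k/r_k$ on $\{|w|\geq r_k\}$. Hence $\kappa$ sends each subset of a fibre of diameter at most $R$ into a member of $\beta$. So $\kappa f$ is a $\beta$-equivalence with inverse $f'\kappa^{-1}$, and $f$ is properly homotopic to a homeomorphism $F$.

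Now $F$ identifies the tangent microbundles of $E$ and $E'$ (see \cite{Mil}), and it commutes up to homotopy with the projections to $M$. Restricting to the zero section, we find that $TM\oplus E$ and $TM\oplus E'$ are isomorphic microbundles. Adding a stable inverse of $TM$ proves the first assertion. If $\dim E<5$, we apply this to $M\times S^5$ in place of $M$.
\end{proof}

Let $\X=G/K$, with base point $o$ and an invariant metric of non-positive curvature. For $y=gH$, put $S_y=gH\cdot o$. This is a complete totally geodesic submanifold of $\X$, and
\[
G/K_H=\{(z,y)\in\X\times G/H: z\in S_y\}.
\]
Let $\Gamma$ be as in Theorem~\ref{thm:main}. The bundle $Y\to\Gamma\bs G/H$ has contractible fibres, so it has a smooth section, which is a homotopy equivalence. In other words, there is a smooth $\Gamma$-equivariant map $c:G/H\to\X$ with $c(y)\in S_y$ for all $y$.

\begin{lem}\label{lem:proper}
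For each $r\geq0$ there is $R(r)$ such that $d(c(y'),S_y)\leq r$ implies $d(c(y'),c(y))\leq R(r)$.
\end{lem}

\begin{proof}
Take a compact set $C$ with $\Gamma C=G/H$, and let $c(C)$ lie in the ball of radius $r_0$ about $o$. We may assume that $y\in C$ and $y'\in\gamma C$ for some $\gamma\in\Gamma$. Then $\gamma^{-1}y$ lies in the compact set $\{y'':d(o,S_{y''})\leq r+r_0\}$. By properness, $\gamma$ belongs to a finite set that depends only on $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
(1) A point of $Y\times_BY$ is the $\Gamma$-orbit of a triple $(z,y_1,y_2)$ with $z\in S_1\cap S_2$, where $S_i=S_{y_i}$. The condition $z=c(y_1)$ defines a closed submanifold $M$, and $M\hookrightarrow Y\times_BY$ is a homotopy equivalence. Fix such a triple.

Let $\sigma_m$ be the geodesic symmetry of $\X$ at $m$, and let $\midp(\cdot,\cdot)$ denote the midpoint. Let $\tau_m\in G$ be the transvection along the geodesic from $z$ to $m$ that acts as $\sigma_m\sigma_z$. Since $\sigma_zS_i=S_i$, we have $S_{\tau_my_i}=\sigma_mS_i$. Put
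\[
e_i(m)=c(\tau_my_i)\in\sigma_mS_i,
\]
and define
\[
f:\X\times S_2\to\X\times S_1,\qquad f(m,s)=\bigl(\midp(s,e_1(m)),\ \sigma_me_1(m)\bigr).
\]
Define $f':\X\times S_1\to\X\times S_2$ by the same formula with $e_2$ in place of $e_1$.

Write $(m',s')=f(m,s)$, $e=e_1(m)$ and $e'=e_2(m')$. Then $m=\midp(s',e)$ and $s=\sigma_{m'}e$. Thus $e\in\sigma_{m'}S_2$, and Lemma~\ref{lem:proper} gives $d(e,e')\leq R(0)$. Let $(a_t)_{0\leq t\leq1}$ be the geodesic from $e$ to $e'$. It lies in $\sigma_{m'}S_2$, so
\[
h_t(m,s)=(m_t,s_t)=\bigl(\midp(s',a_t),\ \sigma_{m'}a_t\bigr)
\]
is a homotopy from the identity to $f'f$. It moves each coordinate by at most $R(0)$.

Next we bound the tracks of $fh$. We have $a_t=\sigma_{m_t}s'\in\sigma_{m_t}S_1$, so $d(e,\sigma_{m_t}S_1)\leq R(0)$. By Lemma~\ref{lem:proper},
\[
d(e_1(m_t),a_t)\leq R_1:=R(R(0))+R(0).
\]
Therefore each coordinate of $f(m_t,s_t)$ is within $R_1$ of the corresponding coordinate of
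\[
\bigl(\midp(s_t,a_t),\ \sigma_{m_t}a_t\bigr)=(m',s').
\]
Exchanging the indices gives $h'$, with the same bounds.

All these maps depend continuously and $\Gamma$-equivariantly on the triple. Moreover, $\Exp_z^{-1}$ identifies $\X\times S_i$ with $T_z\X\oplus T_zS_i$ and does not increase distances. Let $\mathcal P$ and $\mathcal S_i$ be the bundles over $M$ with fibres $T_z\X$ and $T_zS_i$. We have constructed a bounded equivalence
\[
\mathcal P\oplus\mathcal S_2\to\mathcal P\oplus\mathcal S_1 .
\]
Since $\mathcal P=\mathcal S_i\oplus\pr_i^\ast\N$, assertion (1) follows from Lemma~\ref{lem:bounded}.

(2) Restrict (1) to $\{\mathrm{pt}\}\times X$ in a fibre $X\times X$ of $Y\times_BY\to B$, and use Fact~\ref{fact:Nov}.

(3) Here $\p\cap\q$ is a Lie triple system, so $Z_i=\Exp_z((T_zS_i)^\perp)$ is totally geodesic. Let $\psi_i:\X\to Z_i$ be the nearest point projection. It is $1$-Lipschitz. Its fibre over $m$ is $S_{\tau'_my_i}$, where $\tau'_m$ is the transvection taking $z$ to $m$. Put $e_i(m)=c(\tau'_my_i)$ for $m\in Z_i$, and define $f=\psi_2e_1:Z_1\to Z_2$ and $f'=\psi_1e_2$.

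The points $e=e_1(m)$ and $e'=e_2(f(m))$ lie in one fibre of $\psi_2$, so $d(e,e')\leq R(0)$. With $a_t$ as above, $m_t=\psi_1(a_t)$ joins $m$ to $f'f(m)$ and stays within $R(0)$ of $m$. Lemma~\ref{lem:proper} gives $d(e_1(m_t),e)\leq R(R(0))$, so $f(m_t)$ stays within $R(R(0))$ of $f(m)$. By symmetry, we obtain a bounded equivalence $\pr_1^\ast\N\to\pr_2^\ast\N$. Restrict it to $X\times\{\mathrm{pt}\}$ and apply Lemma~\ref{lem:bounded}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coh}.]
The complex-valued invariant forms on $G_U/K_H$ and on $G/K_H$ are described by the same complex $(\Lambda(\g/\mathfrak k_H)^\ast)^{K_H}\otimes\C$. This gives the ring homomorphism
\[
\eta:H^\bl(G_U/K_H;\C)\to H^\bl(Y;\C)
\]
of \cite{KO}, and $\eta\circ\pi^\ast$ is injective by \cite[Section 2]{Mor15}. So it suffices to show that $\eta(J)=0$.

Write $\varpi$ also for $Y\to B$. On invariant forms, $\varpi^\ast\varpi_!$ and the Chern--Weil forms are given by the same formulas on both sides. Hence $\eta$ commutes with $\varpi^\ast\varpi_!$, and $\eta(P_i)=p_i(\N)$. By Theorem~\ref{thm:main}~(1), we have $\pr_1^\ast p_i(\N)=\pr_2^\ast p_i(\N)$. Multiplying by $\pr_2^\ast\eta(u)$ and integrating along the fibres of $\pr_1$ gives
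\[
p_i(\N)\cdot\varpi^\ast\varpi_!\eta(u)=\varpi^\ast\varpi_!(p_i(\N)\cdot\eta(u)).\qedhere
\]
\end{proof}

\section{Reduction to isotropic lines}\label{s:lines}

When $\F=\R$ and $q=1$, the bundle $N$ of the Grassmannian is trivial for infinitely many $p$. We treat this case separately.

\begin{prop}\label{prop:stiefel}
Let $p\geq n\geq3$. If $O(p,n)/(O(p,1)\times O(n-1))$ has a compact Clifford--Klein form, then $p\leq4$.
\end{prop}

\begin{conv}
In this section and the next, $G=O(p,n)$ acts on $\R^{p,0}\oplus\R^{0,n}$. The indefinite form is $\la x,y\ra=(x,\theta y)$, where $(\cdot,\cdot)$ is the Euclidean product and $\theta=\mathrm{diag}(I_p,-I_n)$. The symbol $\perp$ refers to $\la\cdot,\cdot\ra$, and $|\cdot|$ is the Euclidean norm.

We write $\mu_1(g)\geq\dots\geq\mu_n(g)\geq0$ for the logarithms of the $n$ largest singular values of $g$. Multiplying $g$ on either side by $h$ changes each $\mu_i$ by at most $\mu_1(h)$, and $\mu_1+\mu_2$ is subadditive.

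The compact manifold of isotropic $n$-planes is denoted by $\I$ and is given a $K$-invariant Riemannian distance $d$. Its points are the graphs of the isometric embeddings $\R^{0,n}\to\R^{p,0}$.

For a unit isotropic vector $a$, let $b(a,t)\in G$ multiply $a$ by $e^t$ and $\theta a$ by $e^{-t}$, and fix $\{a,\theta a\}^\perp$ pointwise. The positive constants $c,C$ depend on $\Gamma$ and may change from line to line; $C_\delta$ also depends on $\delta$.
\end{conv}

\begin{fact}\label{fact:sharp} {\rm (Kassel--Tholozan \cite[Theorem 1.5]{KT})}
If $\Gamma\bs G/H$ is a compact Clifford--Klein form, the distance from the Cartan projection $\mu(\gamma)$ to $\mu(H)$ is at least $c|\gamma|-C$ for all $\gamma\in\Gamma$. Here $|\gamma|$ is the word length.
\end{fact}

Let $\Gamma$ define a compact form of the space in Proposition~\ref{prop:stiefel}. Since $\mu(H)=\{\mu_2=0\}$, Fact~\ref{fact:sharp} gives
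\begin{equation}\label{eq:sharp}
\mu_2(\gamma)\geq c\mu_1(\gamma)-C\qquad(\gamma\in\Gamma).
\end{equation}
Put $D(g)=\min_{\gamma\in\Gamma}\mu_1(\gamma^{-1}g)$. Choose $R_0$ such that $G=\Gamma\cdot\{\mu_1\leq R_0\}\cdot H$. The same equality then holds for every $K$-conjugate of $H$.

Call $(a,t)$, with $t\geq0$, a \emph{return} of $g$ if $D(gb(a,t))\leq R_0$, and call $a$ a \emph{return direction}. For a return we have $t\geq D(g)-R_0$. Let $v\in\R^{0,n}$ be a unit vector, and apply the Cartan decomposition to the conjugate of $H$ that preserves $\R^{p,0}\oplus\R v$. We find that every $g$ has a return direction of the form $(u+v)/\sqrt2$ with $u\in\R^{p,0}$.

\begin{lem}\label{lem:returns}
Let $(a,t)$ be a return of $g$.
\begin{enumerate}[(1)]
\item If $(a',t')$ is a return of $gh$, then $|\la a,ha'\ra|\leq Ce^{\mu_1(h)+\mu_2(h)-cD(g)}$.
\item If $a'$ is a unit isotropic vector with $|\la a,a'\ra|\geq\delta$, then
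\[
D(gb(a',s))\geq c(D(g)+s)-C_\delta\qquad(s\geq0).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For any $h$, $a'$ and $t'\geq0$, the element $m=b(a,-t)\,h\,b(a',t')$ satisfies $\la a,ma'\ra=e^{t+t'}\la a,ha'\ra$. Hence
\begin{align*}
\mu_1(m)&\geq t+t'+\log|\la a,ha'\ra|,\\
\mu_1(m)+\mu_2(m)&\leq t+t'+\mu_1(h)+\mu_2(h).
\end{align*}
Also, $m=h_1\gamma h_2$ with $\gamma\in\Gamma$, $\mu_1(h_1)\leq R_0$ and $\mu_1(h_2)=D(ghb(a',t'))$.

In case (1), we get $\mu_2(m)\geq c\mu_1(m)-C$ from \eqref{eq:sharp}. Combining the three inequalities gives the claim.

In case (2), take $h=1$ and $t'=s$. Then $\mu_1(m)\geq t+s+\log\delta$ and $\mu_2(m)\leq-\log\delta$. So \eqref{eq:sharp} forces $\mu_1(h_2)\geq c(t+s)-C_\delta$.
\end{proof}

\begin{lem}\label{lem:W}
There is a map $W:G\to\I$ with the following properties.
\begin{enumerate}[(1)]
\item The set of return directions of $g$ is within Hausdorff distance $Ce^{-cD(g)}$ of the unit sphere of $W(g)$.
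\item If $\mu_1(h)\leq1$, then $d(hW(gh),W(g))\leq Ce^{-cD(g)}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $D(g)$ is large. Take return directions $a_i=(u_i+v_i)/\sqrt2$, where $v_1,\dots,v_n$ is an orthonormal basis of $\R^{0,n}$. By Lemma~\ref{lem:returns}~(1), the $u_i$ are orthonormal up to an error $Ce^{-cD(g)}$. Orthonormalizing them gives an isometric embedding, and we let $W(g)$ be its graph.

If $a$ and $w$ are unit isotropic vectors with the same component in $\R^{0,n}$, then
\begin{equation}\label{eq:close}
|a-w|^2=-2\la a,w\ra.
\end{equation}
By Lemma~\ref{lem:returns}~(1), a return direction of $g$ has product at most $Ce^{-cD(g)}$ with every unit vector of $W(g)$. By \eqref{eq:close}, it is close to the unit vector of $W(g)$ with the same component in $\R^{0,n}$. Every such component occurs, which proves (1). The same argument applies to $ha'/|ha'|$ for a return direction $a'$ of $gh$, and this proves (2).
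\end{proof}

For an isotropic line $\ell$ and $W\in\I$, let $\dist(\ell,W)$ be the distance between their unit spheres. If $\ell\not\subset W$, put
\[
\rho_\ell W=\ell+(W\cap\ell^\perp)\in\I.
\]
This is a smooth $G$-equivariant function of $(\ell,W)$, so it is uniformly Lipschitz where $\dist(\ell,W)\geq\delta$. If $\ell=\R a$, then $b(a,s)$ acts trivially on $\ell^\perp/\ell$. It therefore fixes every element of $\I$ containing $\ell$, and $\rho_\ell(b(a,s)W)=\rho_\ell W$.

\begin{lem}\label{lem:V}
There is a continuous map $\ell\mapsto V(\ell)\in\I$ on the space of isotropic lines, with $\ell\subset V(\ell)$, such that
\begin{equation}\label{eq:V}
d\bigl(g^{-1}V(\ell),\ \rho_{g^{-1}\ell}W(g)\bigr)\leq C_\delta e^{-cD(g)}
\quad\text{whenever }\dist(g^{-1}\ell,W(g))\geq\delta.
\end{equation}
Moreover, let $a_0$ be a unit vector in $\ell$ and put $b_s=b(a_0,s)$. As $s\to\infty$, we have $D(b_s)\to\infty$ and $W(b_s)\to\theta\ell\oplus\Pi$, where $\Pi=V(\ell)\cap(\theta\ell)^\perp$.
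\end{lem}

\begin{proof}
\emph{Step 1: convergence along a ray.} Let $a'$ be a unit vector in $\ell'=g^{-1}\ell$, and put $g_s=gb(a',s)$. Suppose that $\dist(\ell',W(g))\geq\delta$ and that $D(g)$ is large in terms of $\delta$. By \eqref{eq:close} and Lemma~\ref{lem:W}~(1), $g$ has a return direction $a$ with $|\la a,a'\ra|\geq\delta_1:=\delta^2/4$. So
\[
D(g_s)\geq c(D(g)+s)-C_\delta
\]
by Lemma~\ref{lem:returns}~(2).

Let $a''$ be a return direction of $g_s$. Lemma~\ref{lem:returns}~(1) gives $|\la a,e^{-s}b(a',s)a''\ra|\leq\delta_1/2$. On the other hand, $|e^{-s}b(a',s)a''-a'|\leq|a''-a'|$. Hence $|a''-a'|\geq\delta_1/2$, and so $\dist(\ell',W(g_s))\geq\delta_1/4$ for all $s\geq0$.

By Lemma~\ref{lem:W}~(2), the plane $\rho_{\ell'}W(g_s)$ moves by at most $C_\delta e^{-cD(g_s)}$ when $s$ increases by at most $1$. It therefore converges as $s\to\infty$, and its limit is within $C_\delta e^{-cD(g)}$ of $\rho_{\ell'}W(g)$.

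\emph{Step 2: definition of $V$.} By \eqref{eq:sharp}, $D(b_s)\geq cs-C$. Since $(\theta a_0,s)$ is a return of $b_s$, we have $\dist(\theta\ell,W(b_s))\to0$. As $\la a_0,\theta a_0\ra=1$, it follows that $\dist(\ell,W(b_s))\geq1/2$ for large $s$. By Step 1 we may define
\[
V(\ell)=\lim_{s\to\infty}\rho_\ell W(b_s).
\]
Any limit point of $W(b_s)$ contains $\theta\ell$ and is sent to $V(\ell)$ by $\rho_\ell$. Hence it equals $\theta\ell\oplus\Pi$.

\emph{Step 3: proof of \eqref{eq:V}.} The estimate is trivial unless $D(g)$ is large, so we may place ourselves in the situation of Step 1. Write $g=kg'$, where $k\in K$, $ka'=a_0$ and $g'\ell'=\ell'$. Then
\[
h_s=b_s^{-1}g_s=k\,b(a',-s)\,g'\,b(a',s)
\]
is bounded for $s\geq0$. Applying Lemma~\ref{lem:W}~(2) a bounded number of times gives $d(h_sW(g_s),W(b_s))\to0$. The elements $g$ and $h_s$ act in the same way on the planes in $\I$ containing $\ell'$. Thus
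\[
g\rho_{\ell'}W(g_s)=\rho_\ell(h_sW(g_s))\to V(\ell),
\]
and \eqref{eq:V} follows from Step 1.

\emph{Step 4: continuity.} Suppose that $\ell_i\to\ell$ and $V(\ell_i)\to V'$. Then $\ell\subset V'$, so $b_s$ fixes $V'$. Apply \eqref{eq:V} to $\ell_i$ and $g=b_s$ with $s$ large, and let $i\to\infty$. We get $d(V',\rho_\ell W(b_s))\leq Ce^{-cs}$. Hence $V'=V(\ell)$.
\end{proof}

\begin{lem}\label{lem:sym}
Let $\ell\perp\ell'$ be isotropic lines with $\ell'\not\subset V(\ell)$. Then $\ell\not\subset V(\ell')$ and $\rho_\ell V(\ell')=\rho_{\ell'}V(\ell)$. In particular, the relation $\ell'\subset V(\ell)$ is symmetric.
\end{lem}

\begin{proof}
In the notation of Lemma~\ref{lem:V}, write $\ell'=\R(x+\lambda a_0)$ with $x\in\{a_0,\theta a_0\}^\perp$. Then $x\notin\Pi$, and $b_s^{-1}\ell'\to\R x$. Applying \eqref{eq:V} to $\ell'$ and $g=b_s$ gives
\[
b_s^{-1}V(\ell')\to\rho_{\R x}(\theta\ell\oplus\Pi)=\theta\ell+\R x+(\Pi\cap x^\perp).
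\]
The limit does not contain $\ell$, so neither does $V(\ell')$. Applying $\rho_\ell$, we obtain
\[
\rho_\ell V(\ell')=\ell+\R x+(\Pi\cap x^\perp)=\rho_{\ell'}V(\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stiefel}.]
The isotropic $2$-planes form a manifold of dimension $2(p+n)-7$. Pairs $\ell\perp\ell'$ with $\ell'\not\subset V(\ell)$ exist, and this condition is open. So on some non-empty open set $\mathcal O$ of isotropic $2$-planes we can write $U=\ell_U\oplus\ell'_U$, continuously in $U$, with $\ell'_U\not\subset V(\ell_U)$.

By Lemma~\ref{lem:sym}, $V(\ell_U)\cap\ell_U'^\perp$ and $V(\ell'_U)\cap\ell_U^\perp$ are hyperplanes in the same $n$-dimensional space. They are distinct, since only the first contains $\ell_U$. Their intersection is $V(\ell_U)\cap V(\ell'_U)$, which therefore has dimension $n-2\geq1$. Consequently
\[
Z_1=\{(x,U): U\in\mathcal O,\ x\text{ is a line in }V(\ell_U)\cap V(\ell'_U)\}
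\]
is a non-empty topological manifold of dimension $2(p+n)-7+(n-3)$. By the symmetry in Lemma~\ref{lem:sym}, it is contained in
\[
Z_2=\{(x,U): x\text{ is an isotropic line and }U\text{ is a $2$-plane in }V(x)\}.
\]
Since $V$ is continuous, $Z_2$ is a topological manifold of dimension $(p+n-2)+2(n-2)$. Invariance of domain gives $2p+3n-10\leq p+3n-6$, that is, $p\leq4$.
\end{proof}

\section{Counting orbit points}\label{s:count}

We now prove Theorem~\ref{thm:sporadic}~(2). Put $n=q+1$ and $p=n+1$, so that $n\geq3$ is odd. Suppose that $\Gamma\subset SO_o(p,n)$ defines a compact form of $\Hyp^{p,q}$. We shall obtain two incompatible estimates on the growth of $\Gamma$. Estimating growth by volumes of subsets at infinity goes back to Sullivan; in higher rank, compare Pozzetti--Sambarino--Wienhard \cite{PSW}.

\begin{fact}\label{fact:anosov} {\rm (Kassel--Tholozan \cite[Theorems 1.5 and 1.11]{KT})}
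The group $\Gamma$ is word hyperbolic, its boundary $\partial\Gamma$ has covering dimension $p-1$, and $\mu_n(\gamma)\geq c|\gamma|-C$ for all $\gamma\in\Gamma$. Moreover, $\Gamma$ is Anosov with respect to the stabilizer of an isotropic $n$-plane. In particular, there is a continuous equivariant map $\partial\Gamma\to\I$, $\xi\mapsto V_\xi$, with $V_\xi\cap V_{\xi'}=0$ for $\xi\neq\xi'$.
\end{fact}

Let $\mathcal D=\{x:\la x,x\ra=1\}$, and let $S^n\subset\mathcal D$ be the unit sphere of $\R^{p,0}$.

\begin{lem}\label{lem:beta}
There is a continuous $\Gamma$-equivariant map $\beta:\mathcal D\to\partial\Gamma$ with $\beta(-x)\neq\beta(x)$ for all $x$.
\end{lem}

\begin{proof}
Let $V\in\I$ be the graph of $\varphi:\R^{0,n}\to\R^{n+1,0}$, and let $\nu(V)\in S^n$ be the positively oriented normal to $\varphi$. The set $V^\perp\cap\mathcal D$ has two components, $A(V)=\nu(V)+V$ and $-A(V)$. By connectedness, $A(gV)=gA(V)$ for $g\in SO_o(p,n)$.

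We claim that $A(V)\cap A(V')\neq\emptyset$ implies $V\cap V'\neq0$. Since $SO_o(p,n)$ is transitive on $\mathcal D$, we may assume that a common point lies in $S^n$. Then $\nu(V)=\nu(V')$, so $\varphi'^{-1}\varphi\in SO(n)$. As $n$ is odd, this rotation fixes a non-zero vector, which proves the claim.

Thus the sets $A(V_\xi)$ are disjoint, and $\xi\mapsto\nu(V_\xi)$ embeds $\partial\Gamma$ in $S^n$. The image has dimension $n$, so it has an interior point. Since $\Gamma$ acts minimally on $\partial\Gamma$, the boundary is a closed $n$-manifold, and the embedding is onto by invariance of domain.

The same applies to every conjugate of $\Gamma$ under $SO_o(p,n)$. Hence each $x\in\mathcal D$ lies in $A(V_\xi)$ for exactly one $\xi$, which we call $\beta(x)$. The map $\beta$ is equivariant, and it is continuous because its graph is closed. Finally, $\beta(-x)\neq\beta(x)$ because $A(V)$ and $-A(V)$ are disjoint.
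\end{proof}

Fix orthonormal bases $u_0,\dots,u_n$ of $\R^{p,0}$ and $v_1,\dots,v_n$ of $\R^{0,n}$, and put $a_j=(u_j+v_j)/\sqrt2$. Every $\gamma\in\Gamma$ can be written as
\[
\gamma=k\,b_\gamma\,k',\qquad k,k'\in K,\quad b_\gamma=\prod_{j=1}^n b(a_j,\mu_j(\gamma)).
\]
Put $\Sigma(\gamma)=\mu_1(\gamma)+\dots+\mu_n(\gamma)$.

\begin{lem}\label{lem:upper}
For $T\geq1$ we have $\sum_{|\gamma|\leq T}e^{-\Sigma(\gamma)}\leq CT$.
\end{lem}

\begin{proof}
As $x$ runs over the compact set $\{x\in\mathcal D:|x|\leq2\}$, the pair $(\beta(-x),\beta(x))$ stays in a compact set of pairs of distinct points. So every geodesic of the Cayley graph joining these two points passes within a bounded distance of $1$.

Fix $x\in S^n$ and a geodesic from $\beta(-x)$ to $\beta(x)$. By equivariance, all $\gamma$ with $|\gamma^{-1}x|\leq2$ lie within a uniformly bounded distance of this geodesic. Hence
\[
\#\{\gamma:|\gamma|\leq T,\ |\gamma^{-1}x|\leq2\}\leq CT.
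\]
Now fix $\gamma$. For $x=k\sum_{j=0}^n x_ju_j\in S^n$ we have
\[
|\gamma^{-1}x|^2=x_0^2+\sum_{j=1}^nx_j^2\cosh2\mu_j(\gamma).
\]
So $\{x\in S^n:|\gamma^{-1}x|\leq2\}$ has measure at least $ce^{-\Sigma(\gamma)}$. The lemma follows by integrating the count over $S^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sporadic} (2).]
Let $\Omega=\{x:-2\leq\la x,x\ra\leq-1\}$ and $\Omega_R=\{x\in\Omega:|x|\leq R\}$. By cocompactness, $\Omega=\Gamma\Omega_R$ for some $R$. For large $T$, the Lebesgue measure of $\Omega_{e^T}$ is at least $ce^{(p+n-2)T}$.

The measure of $\gamma\Omega_R\cap\Omega_{e^T}$ equals that of $\{x\in\Omega_R:|b_\gamma x|\leq e^T\}$. On the latter set,
\[
|(x,a_j)|\leq e^{T-\mu_j(\gamma)}\qquad(1\leq j\leq n).
\]
Using these bounds for $j<n$, we see that the measure is at most
\[
Ce^{(n-1)T+\mu_n(\gamma)-\Sigma(\gamma)}.
\]
Furthermore, a point $x\in\Omega_R$ satisfies
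\[
-1\geq\la x,x\ra=(x,u_0)^2+2\sum_{j=1}^n(x,a_j)(x,\theta a_j),
\]
so $|(x,a_j)|\geq1/(2nR)$ for some $j$. Thus the set is empty unless $\mu_n(\gamma)\leq T+C$, and in that case $|\gamma|\leq CT$ by Fact~\ref{fact:anosov}.

Summing over $\gamma$ and using Lemma~\ref{lem:upper}, we obtain
\[
e^{(p+n-2)T}\leq Ce^{nT}\sum_{|\gamma|\leq CT}e^{-\Sigma(\gamma)}\leq CTe^{nT}
\]
for all large $T$. This forces $p\leq2$, whereas $p\geq4$.
\end{proof}

\section{Examples}

It remains to prove Theorem~\ref{thm:grass} and Theorem~\ref{thm:sporadic}~(1).

\begin{proof}[Proof of Theorem~\ref{thm:grass}.]
In the listed cases, Kobayashi obtained standard compact forms from the subgroups $Sp(p/2,1)$, $G_{2(2)}$ and $Spin(4,3)$, respectively (see \cite{KY}).

Conversely, suppose that a compact form exists. The orbit $X$ is the Grassmannian of $r$-planes in $\F^{q+r}$. As a real bundle, $N$ is the sum of $p$ copies of the tautological bundle $\tau$. By Theorem~\ref{thm:main}~(2), we have $p_1(\tau)=0$ in $H^4(X;\Q)$ and $w(\tau)^p=1$. The first condition fails in each of the following cases.
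\begin{itemize}
\item $\F=\Ha$. Then $X$ contains $\Ha P^1$, on which $\tau$ is stably the Hopf bundle. So $p_1(\tau)$ restricts to twice a generator.
\item $\F=\C$ and $\max\{q,r\}\geq2$. Then $X$ contains a copy of $\C P^2$ on which $\tau$ or its complement is stably the Hopf bundle. So $p_1(\tau)$ restricts to a generator.
\item $\F=\R$ and $q,r\geq2$. Then $X$ contains the Grassmannian of $2$-planes in $\R^4$. On its double cover $S^2\times S^2$, the class $p_1(\tau)$ is the square of the Euler class of the tautological plane bundle, which is non-zero.
\end{itemize}
If $\F=\C$ and $q=r=1$, then $X=\C P^1$, and $w_2(N)=0$ means that $p$ is even.

Finally, let $\F=\R$, $q=1$ and $n=r+1\geq3$. Then $X=\R P^{n-1}$, and $w(N)=(1+x)^{-p}$ in $\F_2[x]/(x^n)$. This equals $1$ only if the largest power of $2$ dividing $p$ is at least $n$. In particular $p\geq n$, and Proposition~\ref{prop:stiefel} gives $p\leq4$. Hence $p=4$ and $n\in\{3,4\}$.
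\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sporadic} (1).]
Suppose that $\Gamma\bs G/H$ is compact, with $\Gamma$ torsion-free. We use rational cohomology. Here $K=U(4)$ and $K_H=U(3)\times U(1)$. Let $V$ be the complex bundle of rank $4$ over $B$ defined by the standard representation of $K$, with Chern classes $c_i$. Then $Y=P(V)$. Let $L\subset V$ be the tautological line bundle, and put $Q=V/L$ and $x=c_1(L)$.

The representations $\p$ and $\p\cap\h$ define the bundles $S^2V$ and $Q\otimes L$. Since $S^2V$ comes from $B$, Theorem~\ref{thm:main}~(1) shows that the class
\[
p_1(Q\otimes L)=c_1^2-2c_2+2c_1x
\]
has equal pull-backs to $Y\times_BY$. By the Leray--Hirsch theorem, $c_1=0$.

The bundle $V\oplus\overline V$ is flat, so $(1+c_2+c_4)^2-c_3^2=1$. This gives $c_2=0$, $c_4=0$ and $c_3^2=0$. The relation of the projective bundle becomes $x^4=c_3x$, and therefore $x^7=0$.

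On the other hand, $G/H$ is a $20$-dimensional elliptic adjoint orbit. The determinant character of $U(3,1)$ defines a line bundle on $\Gamma\bs G/H$ whose first Chern class is represented by an invariant symplectic form. By compactness, the tenth power of this class is non-zero. Under the homotopy equivalence $Y\to\Gamma\bs G/H$, the class pulls back to $\pm c_1(\det Q\otimes L^{-1})=\mp2x$. This contradicts $x^7=0$.
\end{proof}

\section{Some remarks}\label{s:remarks}

\begin{rem}
In \cite[Section 1.2]{KMT}, the authors go through all classical symmetric spaces for which Problem~\ref{prob} was still open. Theorems~\ref{thm:grass} and~\ref{thm:sporadic} decide every case that remains on their list, except for real pseudo-hyperbolic spaces. We have not examined the exceptional symmetric spaces.
\end{rem}

\begin{rem}
Our methods fall short of the space form conjecture. For $\Hyp^{p,q}$, the bundle $N$ is trivial whenever $2^{\nu(q)}$ divides $p$, so parts (2) and (3) of Theorem~\ref{thm:main} say nothing in the open cases. The argument of Section~\ref{s:count} needs $V^\perp\cap\mathcal D$ to be disconnected, which happens only for $p=q+2$. The smallest signatures still undecided are $(8,2)$, $(8,4)$, $(8,5)$ and $(12,2)$.
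\end{rem}

\begin{rem}
For symmetric spaces, the bounded equivalence constructed in the proof of Theorem~\ref{thm:main}~(3) trivializes the sphere bundle of $N$ up to fibre homotopy. It therefore recovers \cite[Theorem 1.3]{KMT}. For other spaces our conclusion is only stable, and it implies only the stable form of that theorem. We do not know whether $N$ must be trivial as a vector bundle.
\end{rem}

\end{document}
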